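\documentclass[10pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\core}{core}

\title{Neighborhood Queries Suffice for Spectral Algorithms\\ on Compressed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Clique covers, DAG compressions, graph powers and transitive closures describe dense graphs in little space. They may describe the same edge many times, which makes it hard even to count the edges. They do make one operation fast: given a vertex set $S$, find the vertices adjacent to $S$. We show that polylogarithmically many such \emph{neighborhood queries}, and $\Ot(n)$ further time, suffice to compute $(1\pm\eps)$ spectral approximations of the Laplacian and its pseudoinverse, for every simple graph and every fixed $\eps>0$. The approximations are linear circuits of size $\Ot(n)$. On each of these representations, Laplacian systems, effective resistances, the spectral gap and minimum $s$--$t$ cuts can therefore be approximated in time nearly linear in the compressed size.

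The proof also shows that any weighted Laplacian system can be solved with polylogarithmically many matrix--vector products and nearly linear further time. Earlier algorithms needed either $\Ot(n^2)$ time or $n^{o(1)}$ products. For a clique or biclique cover of total size $\sigma$, we obtain a subgraph spectral sparsifier in $\Ot(\sigma/\eps^2)$ time. We also approximate minimum cut, densest subgraph and core numbers within $1+\eps$ in $\Ot(\sigma)$ time, whereas their exact values require $\sigma^{2-o(1)}$ time under the Orthogonal Vectors hypothesis.

\section{Introduction}

An algorithm for a compressed graph should run in time close to the compressed size. This goal goes back to Feder and Motwani~\cite{FM}. Ullah and Pothen~\cite{UP} recently pursued it for a graph given as a union of cliques of total size $\sigma$. They compute search forests, maximal independent sets, colorings, and approximate matchings and vertex covers in $\Ot(\sigma)$ time. They ask which other running times survive when the number of edges is replaced by $\sigma$, and they single out clustering, densest subgraph and core decomposition.

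These problems differ from the solved ones in a basic way. A search forest or a matching is unaffected when an edge is listed twice, but cuts, degrees and eigenvalues are not. Adding up the Laplacians of the cliques gives the Laplacian of a multigraph that can be polynomially far from the intended graph. The overlap cannot be removed exactly in subquadratic time, under a standard hypothesis (Theorem~\ref{thm:cover}(c)). We show that it can be removed approximately, and that almost nothing about the representation is needed to do so.

A \emph{neighborhood query} to a graph $G=(V,E)$ takes a set $S\subseteq V$ and returns the vertices outside $S$ that have a neighbor in $S$. It is a Boolean matrix--vector product, so it does not see multiplicities. Table~\ref{tab:reps} lists representations on which it amounts to a scan or a graph search.

\begin{table}[h]
\centering
\caption{Representations with fast neighborhood queries. Additive terms $\Ot(n)$ are omitted.}
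\label{tab:reps}
\begin{tabular}{@{}ll@{}}
\toprule
\textbf{The graph $G$} & \textbf{Time per query}\\
\midrule
Union of cliques or bicliques of total size $\sigma$ & $O(\sigma)$\\
Graph with a DAG compression~\cite{BMT} of size $\sigma$ & $O(\sigma)$\\
Comparability graph of a DAG with $\sigma$ arcs & $O(\sigma)$\\
Pairs within distance $r$ in a graph with $\sigma$ weighted edges (includes graph powers) & $\Ot(\sigma)$\\
Undirected graph of a Boolean product of matrices with $\sigma$ nonzeros in total & $O(\sigma)$\\
\bottomrule
\end{tabular}
\end{table}

Write $X\approx_\eps Y$ if $(1-\eps)Y\preceq X\preceq(1+\eps)Y$. A \emph{linear circuit} for a matrix is a sequence of additions and scalar multiplications that multiplies a vector by that matrix. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G$ be a simple $n$-vertex graph with Laplacian $L$, and let $\eps\in(0,1)$. A randomized algorithm that makes $\poly(\eps^{-1}\log n)$ neighborhood queries and uses $n\cdot\poly(\eps^{-1}\log n)$ further time returns, with high probability,
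\begin{itemize}
\item[(a)] linear circuits for matrices $\widetilde L$ and $Z$ with $\widetilde L\approx_\eps L$ and $ZZ^\top\approx_\eps L^+$, and
\item[(b)] a weighted graph $H$ on $V$ with $\Ot(n)$ edges and $L\preceq L_H\preceq O(\log^9 n)\,L$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:apps}
Fix $\eps>0$, and suppose that a neighborhood query takes $\Ot(\sigma)$ time. In $\Ot(\sigma+n)$ time one can solve a system $Lx=b$ to relative error $\eps$ in the $L$-norm. In the same time one can approximate, within $1+\eps$, the least nonzero eigenvalue of $L$, a minimum $s$--$t$ cut, and all effective resistances (as squared distances in dimension $O(\log n)$).
\end{corollary}

Polylogarithmically many neighborhood queries were known to suffice for a spanning forest, by work of Auza and Lee~\cite{AL}. Theorem~\ref{thm:main} shows that they determine every cut within $1\pm\eps$. A quantum algorithm can simulate a neighborhood query with $O(\log n)$ cut queries~\cite{LSZ,AL}. Hence polylogarithmically many quantum cut queries approximate all cuts of a simple graph, including its edge connectivity, for which the exact algorithm of Apers et al.~\cite{AEG} uses $\Ot(\sqrt n)$ queries. The polynomial dependence on $1/\eps$ cannot be avoided: accuracy $n^{-2}$ determines the graph, and each query returns only $n$ bits.

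One half of the proof applies to weighted graphs and ordinary matrix--vector products. It shows that, up to polylogarithmic factors, solving a Laplacian system is no harder than multiplying by the Laplacian.

\begin{theorem}\label{thm:real}
Let $L$ be the Laplacian of an $n$-vertex graph with edge weights in $[1,W]$, and let $\Ot$ hide powers of $\log(nW)$. With $\Ot(1)$ products $x\mapsto Lx$ and $\Ot(n)$ further time one can compute, with high probability, a graph $H$ with $\Ot(n)$ edges and $L\preceq L_H\preceq O(\log^9(nW))\,L$. Consequently, $Lx=b$ can be solved to relative error $\eps$ with $\Ot(\log(1/\eps))$ products and $\Ot(n\log(1/\eps))$ further time.
\end{theorem}

There are two earlier results in this model. Jambulapati et al.~\cite{JLM} use $\Ot(1)$ products and obtain a $(1+\eps)$-approximation, but take $\Ot(n^2)$ time. Jambulapati, Li and Tian~\cite{JLT} take $n^{1+o(1)}$ time, use $n^{o(1)}$ products, and obtain an $n^{o(1)}$-approximation. Both need numerical products with $L$, which the representations in Table~\ref{tab:reps} do not supply.

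For covers we can go further and sample the edges of $G$ independently. This settles the running time, up to polylogarithmic factors, for the approximate versions of the problems below.

\begin{theorem}\label{thm:cover}
Let $G$ be a simple graph without isolated vertices, given by a clique or biclique cover of total size $\sigma$.
\begin{itemize}
\item[(a)] A reweighted subgraph $H$ with $O(n\eps^{-2}\log n)$ edges and $L_H\approx_\eps L$ can be computed in $\Ot(\sigma/\eps^2)$ time.
\item[(b)] A global minimum cut, a densest subgraph and all core numbers can be approximated within $1+\eps$ in $\Ot(\sigma)\poly(1/\eps)$ time.
\item[(c)] Under the Orthogonal Vectors hypothesis, none of the three values in (b) can be computed exactly in $O(\sigma^{2-\delta})$ time for a constant $\delta>0$, even for clique covers.
\end{itemize}
The algorithms in (a) and (b) succeed with high probability.
\end{theorem}

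The results have three limitations. The $(1\pm\eps)$-approximation in Theorem~\ref{thm:main} is a circuit and need not be the Laplacian of a graph. Theorem~\ref{thm:cover} uses $\Ot(\sigma)$ space for fixed $\eps$, while the cover-parsimonious algorithms of~\cite{UP} use $O(\sigma)$. Finally, the hidden exponents are large, and we make no claim of practical efficiency.

\paragraph{Organization.} Section~\ref{sec:prelim} collects standard tools. The main algorithm approximates $L+\gamma I$ for geometrically decreasing $\gamma$ by alternating two steps. Section~\ref{sec:precond} turns an accurate circuit into a crude sparse graph, and proves Theorem~\ref{thm:real}. Section~\ref{sec:boolean} uses neighborhood queries to turn a crude sparse graph into an accurate circuit, and proves Theorem~\ref{thm:main}. Section~\ref{sec:cover} treats covers, and Section~\ref{sec:conc} lists open problems. Appendix~\ref{app:deferred} contains the deferred proofs, and Appendix~\ref{app:related} records the sources of the techniques.

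\section{Preliminaries}\label{sec:prelim}

Edge weights $w_{uv}$ lie in $[1,W]$, with $W=1$ for simple graphs. We write $N(v)$ for the set of neighbors of $v$, and $w(S,T)$ for the total weight between disjoint sets $S$ and $T$. The Laplacian is defined by $x^\top Lx=\sum_{uv\in E}w_{uv}(x_u-x_v)^2$. Its nonzero eigenvalues lie in $[n^{-2},nW]$. We put $\|x\|_B^2:=x^\top Bx$ and $\ell:=\lceil\log_2(nW)\rceil$, and $\Ot$ hides powers of $\ell$.

We count real arithmetic operations and assume that $n$ exceeds a large constant. The symbol $c_0$ denotes a sufficiently large constant. Every random step uses fresh randomness. Statements made with high probability fail with probability $(nW)^{-c_0}$, and we leave the union bound over them implicit. Reversing a linear circuit gives a circuit of essentially the same size for the transpose.

\begin{fact}[Johnson--Lindenstrauss~\cite{JL}]
Let $Y$ be a matrix with rows $y_v$, $v\in V$. Multiplying $Y$ by $k=O(\ell)$ scaled Gaussian vectors gives points $z_v\in\R^k$ such that, with high probability, $\|y_u-y_v\|\le\|z_u-z_v\|\le2\|y_u-y_v\|$ and $\|y_v\|\le\|z_v\|\le2\|y_v\|$ for all $u,v$. We call $z$ a \emph{sketch} of $Y$.
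\end{fact}

\begin{fact}[Matrix Bernstein~\cite{Tropp}]\label{fact:bern}
Let $X_i$ be independent mean-zero matrices with at most $n$ rows and columns. Suppose that $\|X_i\|$, $\|\sum_i\mathbb E X_iX_i^\top\|$ and $\|\sum_i\mathbb E X_i^\top X_i\|$ are all at most $\nu\le1/\ell$. Then $\|\sum_iX_i\|=O(\sqrt{\nu\ell})$ with high probability.

In particular, let $f_i$ be quadratic forms with $0\le f_i(x)\le\eta_i\|x\|_B^2$ and $\sum_if_i(x)\le\Gamma\|x\|_B^2$, where $B\succ0$ and $\Gamma\ge1\ge\delta$. Keep each $f_i$ independently with probability $p_i\ge\min\{1,c_0\eta_i\Gamma\ell/\delta^2\}$, and give it weight $1/p_i$. With high probability the sum changes by at most $\delta\|x\|_B^2$, for all $x$ simultaneously.
\end{fact}

\begin{fact}[Approximate Cholesky factorization~\cite{KS}]\label{fact:chol}
Let $B$ be the sum of a Laplacian with $\Ot(n)$ edges and a positive diagonal matrix. In $\Ot(n)$ time one can compute, with high probability, a circuit for a square matrix $Z_B$ with $I/3\preceq Z_B^\top BZ_B\preceq I$. A Neumann series then gives a circuit of size $\Ot(n\log(1/\delta))$ for a matrix $\approx_\delta B^{-1}$.
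\end{fact}

A \emph{preconditioner} is a matrix $B=L_H+\beta I$, where $\beta>0$ and $H$ is a graph with $\Ot(n)$ edges and arbitrary positive weights.

\begin{lemma}\label{lem:normal}
Let $B$ be a preconditioner with $M\preceq B\preceq2\kappa M$, and let $\widetilde M\approx_\eps M$ with $\eps\le1/10$. There is an explicit square matrix $Z$ with $Z^\top MZ\approx_{3\eps}I$ such that $Z$ and $Z^\top$ can be applied using $O(\kappa\log(\kappa/\eps))$ products with $\widetilde M$, $Z_B$ and $Z_B^\top$.
\end{lemma}
\begin{proof}
The spectrum of $Y:=Z_B^\top\widetilde MZ_B/2$ lies in $[1/(14\kappa),1]$. Truncate the binomial series of $t^{-1/2}$ around $1$ at degree $O(\kappa\log(\kappa/\eps))$. The resulting polynomial $q$ has $|tq(t)^2-1|\le\eps$ on this interval. For $Z:=Z_Bq(Y)/\sqrt2$ we get $Z^\top\widetilde MZ=Yq(Y)^2\approx_\eps I$.
\end{proof}

The next lemma expresses squared distances through a few complete bipartite graphs.

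\begin{lemma}\label{lem:rect}
Let $z_v\in\R^k$ be points with $r:=\max_v\|z_v\|$, and let $\theta\in(0,1/2)$. One can compute $O(k\log(k/\theta))$ triples $(\lambda_i,S_i,T_i)$, in $O(n)$ time each, with $\lambda_i>0$ and $S_i\cap T_i=\emptyset$, such that the following holds. If $\rho_z(u,v)$ is the sum of $\lambda_i$ over the triples with one of $u,v$ in $S_i$ and the other in $T_i$, then
\[\|z_u-z_v\|^2-\theta r^2\le\rho_z(u,v)\le22\|z_u-z_v\|^2 .\]
\end{lemma}
\begin{proof}
For each coordinate $j$ and each power of two $s\in[\frac r4\sqrt{\theta/k},r]$, color $v$ by $\lfloor z_v(j)/s\rfloor\bmod8$. Output every unordered pair of color classes at cyclic distance at least $2$, with $\lambda=16s^2$.

Let $\Delta=|z_u(j)-z_v(j)|$. A scale $s$ contributes to $\rho_z(u,v)$ at most once for this coordinate, and only if $s<\Delta$. The total contribution is thus at most $\frac{64}3\Delta^2$. If $\Delta\ge r\sqrt{\theta/k}$, some scale has $2s\le\Delta<4s$. At that scale the two floors differ by $2$, $3$ or $4$, so it contributes $16s^2>\Delta^2$. The remaining coordinates account for at most $\theta r^2$.
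\end{proof}

\section{Sparse Preconditioners from Products}\label{sec:precond}

Fix $\gamma\in[(nW)^{-10},nW]$ and put $M:=L+\gamma I$. This section builds a preconditioner for $M$ without finding a single edge of $G$. It uses two kinds of access.

\begin{definition}[Normalizer and Degree Query]
A \emph{normalizer} is a square matrix $Z$ with $I/2\preceq Z^\top MZ\preceq I$. A \emph{degree query} takes a set $Y$ and returns, for every $v\notin Y$, a number between $w(v,Y)$ and $2w(v,Y)$.
\end{definition}

\subsection{Transport between Two Sets}

Given disjoint sets $S$ and $T$, we want a sparse graph that carries about as much weight between them as $G$ does, and whose Laplacian is not much larger than $M$.

Make two degree queries. Let $D_v$ be the estimate of $w(v,T)$ for $v\in S$, the estimate of $w(v,S)$ for $v\in T$, and zero otherwise. Write $D(P):=\sum_{v\in P}D_v$. For a partition $\cP$ of $V$, define the matrix $\Var_\cP$ by
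\[x^\top\Var_\cP x:=\sum_{P\in\cP}\min_{a\in\R}\sum_{v\in P}D_v(x_v-a)^2 .\]
It can be applied in $O(n)$ time, and refining $\cP$ can only decrease it in the order $\preceq$. Figure~\ref{fig:transport} refines $\cP$ until $\Var_\cP$ is dominated by a small multiple of $M$.

\begin{figure}[h]
\centering
\fbox{\begin{minipage}{0.88\linewidth}
\underline{\textsc{Transport}$(S,T)$}
\begin{enumerate}
\item Set $\cP\gets\{V\}$, $p\gets2\ell+1$ and $R\gets p^2$.
\item Repeat $R$ times, with $X:=Z^\top\Var_\cP Z$:
\begin{enumerate}
\item From a sketch of $X^\ell$, compute $\hat t\in[t,4t]$, where $t:=\tr X^{p-1}$. If $\hat t=0$, go to Step~3.
\item Compute a sketch $z$ of $Y:=ZX^\ell$ in $\R^k$.
\item Split each part of $\cP$ by the cells of a randomly shifted grid of side $s:=16R\sqrt{k\hat t/D(V)}$.
\end{enumerate}
\item In each part $P$, greedily join $P\cap S$ to $P\cap T$ by at most $|P|$ edges of total weight $\min\{D(P\cap S),D(P\cap T)\}$, so that each $v$ has weighted degree at most $D_v$. Return these edges.
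\end{enumerate}
\end{minipage}}
\caption{Transport inside the parts of a refined partition.}
\label{fig:transport}
\end{figure}

\begin{lemma}\label{lem:transport}
Let $Z$ be a normalizer. With two degree queries, $\Ot(1)$ products with $Z$ and $Z^\top$, and $\Ot(n)$ time, one can find with high probability a graph $F$ with at most $n$ edges, all between $S$ and $T$, that has total weight at least $w(S,T)/2$ and satisfies $L_F\preceq O(\ell^6)M$.
\end{lemma}
\begin{proof}
Let $m:=w(S,T)$, so $2m\le D(V)\le4m$. We may assume $m>0$. Let $F$ be the output of \textsc{Transport}.

We first bound the weight of $F$. In each round,
\[\sum_{uv\in E}w_{uv}\|z_u-z_v\|^2\le4\tr(Y^\top LY)\le4t .\]
The grid separates $u$ and $v$ with probability at most $\sqrt k\,\|z_u-z_v\|/s$. By Cauchy--Schwarz, the expected weight of the $S$--$T$ edges it separates is at most $2\sqrt{kmt}/s\le m/(4R)$. By Markov's inequality, with constant probability the final parts contain $S$--$T$ edges of weight at least $m/2$. Since $\min\{D(P\cap S),D(P\cap T)\}\ge w(P\cap S,P\cap T)$, the weight of $F$ is then at least $m/2$.

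We next bound $L_F$. Let $\cP'$ and $X'$ be the partition and the matrix after a round. Within a part of $\cP'$, any two rows of $Y$ are at distance at most $s\sqrt k$. Therefore
\[\tr(X^{p-1}X')=\tr(Y^\top\Var_{\cP'}Y)\le D(V)ks^2\le K\tr X^{p-1},\qquad K:=1024R^2k^2=O(\ell^6).\]
Let $g_i$ be an orthonormal eigenbasis of $X'$, with eigenvalues $\xi_i$. Since $0\preceq X'\preceq X$, Jensen's inequality gives $g_i^\top X^{p-1}g_i\ge(g_i^\top Xg_i)^{p-1}\ge\xi_i^{p-1}$. Hence $\tr(X^{p-1}X')\ge\tr X'^p$. In terms of the Schatten norm, H\"older's inequality gives $\tr X^{p-1}\le n^{1/p}\|X\|_p^{p-1}\le2\|X\|_p^{p-1}$. Combining these bounds,
\[\frac{\|X'\|_p}{2K}\le\Bigl(\frac{\|X\|_p}{2K}\Bigr)^{1-1/p}.\]
Initially $\|X\|_p\le4nW/\gamma=2^{O(\ell)}$. As $(1-1/p)^R\le e^{-p}$, at the end $\|X\|=O(K)$, and so $\Var_\cP\preceq O(K)M$. Every edge of $F$ lies inside a part, and $(x_u-x_v)^2\le2(x_u-a)^2+2(x_v-a)^2$ for all $a$. Thus $L_F\preceq2\Var_\cP\preceq O(\ell^6)M$.

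This last bound holds whenever the sketches are correct. Run the procedure $O(\ell)$ times with the same $D$ and return the heaviest output.
\end{proof}

\subsection{Combining Transports}

\begin{lemma}\label{lem:refresh}
There is $\kappa=O(\ell^9)$, depending only on $n$ and $W$, with the following property. Given a normalizer $Z$, one can compute with high probability a preconditioner $B$ with $M\preceq B\preceq\kappa M$, using $\Ot(1)$ degree queries, $\Ot(1)$ products with $Z$ and $Z^\top$, and $\Ot(n)$ time.
\end{lemma}
\begin{proof}
We use matrix multiplicative weights for $\kappa$ rounds. Round $j$ produces a matrix $N_j=\gamma I+\sum_iL_{F_i}$, where the $F_i$ are $O(\ell^2)$ outputs of Lemma~\ref{lem:transport}. Hence $N_j\preceq K_1M$ for a fixed $K_1=O(\ell^8)$, and $A_j:=Z^\top N_jZ/K_1\preceq I$. Set $\kappa:=\lceil1408K_1(1+\ln n)\rceil$.

In round $j$, put $\Sigma:=A_1+\dots+A_{j-1}$ and $\Omega:=e^{-\Sigma}$. Compute a sketch $z$ of $Y:=Z(I-\Sigma/(2\kappa^2))^{\kappa^2}$. Apply Lemma~\ref{lem:rect} to $z$ with $\theta=\gamma/(n^2W)$, and let $F_i$ be the graph that Lemma~\ref{lem:transport} returns for $(S_i,T_i)$. This defines $N_j$.

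Since $0\preceq\Sigma\preceq\kappa I$, we have $\frac12Z\Omega Z^\top\preceq YY^\top\preceq Z\Omega Z^\top$. For a matrix $N=L_F+\gamma I$, where $F$ has weights $f_{uv}$, write
$\langle N\rangle:=\sum_{uv}f_{uv}\|z_u-z_v\|^2+\gamma\sum_v\|z_v\|^2$. The sketch guarantees
\[\tfrac12\tr(Z^\top NZ\Omega)\le\langle N\rangle\le4\tr(Z^\top NZ\Omega).\]
Each edge $uv$ of $F_i$ has $22\|z_u-z_v\|^2\ge\lambda_i$, and $F_i$ has weight at least $w(S_i,T_i)/2$. Moreover,
\[\sum_i\lambda_iw(S_i,T_i)=\sum_{uv\in E}w_{uv}\rho_z(u,v)\ge\sum_{uv\in E}w_{uv}\|z_u-z_v\|^2-\gamma\max_v\|z_v\|^2 .\]
It follows that $44\langle N_j\rangle\ge\langle M\rangle\ge\frac14\tr\Omega$, and so $\tr(A_j\Omega)\ge\tr\Omega/(704K_1)$. The Golden--Thompson inequality and $e^{-A_j}\preceq I-A_j/2$ give
\[\tr e^{-\Sigma-A_j}\le\Bigl(1-\frac1{1408K_1}\Bigr)\tr e^{-\Sigma}.\]
The trace starts at $n$, so after $\kappa$ rounds it is at most $1/e$. Thus $\sum_jA_j\succeq I\succeq Z^\top MZ$. The preconditioner $B:=\sum_jN_j/K_1$ satisfies $M\preceq B\preceq\kappa M$.
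\end{proof}

We keep this value of $\kappa$ for the rest of the paper. Since $n$ is large, $\kappa\le nW$.

\begin{proof}[Proof of Theorem~\ref{thm:real}]
A degree query costs one product, since $w(v,Y)=-(L\mathbf 1_Y)_v$ for $v\notin Y$. We maintain a preconditioner with
\begin{equation}\label{eq:inv}
M\preceq B\preceq2\kappa M ,
\end{equation}
starting from $\gamma=nW$ and $B=2\gamma I$. Lemma~\ref{lem:normal}, with $\widetilde M=M$ and $\eps=1/10$, gives a normalizer after scaling. Lemma~\ref{lem:refresh} then gives a new $B$ with $M\preceq B\preceq\kappa M$. We halve $\gamma$, and \eqref{eq:inv} holds again. Each new $B$ is an explicit sparse matrix, so the costs of the steps simply add. After $O(\ell)$ steps, $\gamma\le(nW)^{-9}$.

It remains to remove $\gamma$. Write $B=L_H+\beta I$ and merge parallel edges of $H$. By \eqref{eq:inv}, $\beta\le2\kappa\gamma$, and the edges of $H$ leaving a component of $G$ have total weight at most $2\kappa\gamma n$. Delete every edge of weight at most $2\kappa\gamma n$, and call the result $H'$. Then $L_{H'}$ vanishes on the kernel of $L$, and
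\[0\preceq B-L_{H'}\preceq4\kappa\gamma n^2I\preceq\tfrac12n^{-2}I .\]
The nonzero eigenvalues of $L$ are at least $n^{-2}$, so $L/2\preceq L_{H'}\preceq4\kappa L$. Return $H'$ with doubled weights. The statement on linear systems follows from Richardson iteration, preconditioned by a Laplacian solver~\cite{KS} for $H'$.
\end{proof}

\section{Spectral Approximation from Neighborhood Queries}\label{sec:boolean}

Now $G$ is simple and we have only neighborhood queries. Given a preconditioner $B$ satisfying \eqref{eq:inv}, we construct a circuit for a matrix $\widetilde M\approx_\eps M$.

The usual method samples edges independently. Our queries instead reveal whole stars: we can learn all edges at a set of sampled vertices, provided that no vertex has many sampled neighbors. We split each vector into a smooth part, which has low effective rank, and a rough part, for which an additive approximation is enough. Sampling stars then works for both.

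\subsection{Sampling and Counting Neighbors}

The following lemma is a form of parallel group testing, as in~\cite{AL}. Its proof is in Appendix~\ref{app:list}.

\begin{lemma}\label{lem:list}
Let $Y\subseteq V$ and $j\ge1$. With $\Ot(j)$ neighborhood queries and $\Ot(jn)$ time one can obtain, with high probability and for every $v\in V$:
\begin{itemize}
\item[(a)] $j$ independent uniform samples from $N(v)\cap Y$ if it is nonempty (samples for different $v$ may be correlated);
\item[(b)] all of $N(v)\cap Y$ if it has at most $j$ elements, and $j+1$ of its elements otherwise;
\item[(c)] an estimate of $|N(v)\cap Y|$ within a factor $1\pm j^{-1/2}$.
\end{itemize}
\end{lemma}

Part (c) implements degree queries. After rounding up, it gives each nonzero count $d$ a \emph{rounded estimate}, which is a power of two in $[d,4d]$. With $\Ot(1)$ calls it also estimates, within a constant factor and for all $v$ at once, two kinds of sums. One is $\sum_{u\in N(v)\cap Y}\rho_z(u,v)$, which is a positive combination of counts. The other is $\sum_{u\in N(v)\cap Y}\tau_u$ for given positive numbers $\tau_u$ in a polynomial range, which we group by powers of two.

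\subsection{Smoothing and Peeling}

For sets $U,C\subseteq V$, which may overlap, let $E(U,C)$ be the set of ordered adjacent pairs in $U\times C$.

\begin{lemma}\label{lem:filter}
Suppose that $C\ne\emptyset$, $b\ge1$, and every $c\in C$ has $d_c\in[b/4,b]$ neighbors in $U$. For $u\in U$ let $d'_u:=|N(u)\cap C|$, and suppose that numbers $\alpha_u\in[d'_u,4d'_u]$ are given. In $\Ot(n)$ time one can compute, with high probability, a circuit $Q$ and a function $\rho=n^{-2}+\rho_z$ given by $\Ot(1)$ triples, such that
\[\sum_{uv\in E}\rho(u,v)=O(|U|/b).\]
Moreover, whenever $\|x\|_B\le1$, the vectors $y:=Qx$ and $h:=x-y$ satisfy
\[\|y\|_B\le2,\qquad\sum_{u\in U}\alpha_uh_u^2+b\sum_{c\in C}h_c^2=O(\ell),\qquad(y_u-y_v)^2\le\rho(u,v)\ \text{ for all }u,v .\]
\end{lemma}
\begin{proof}
Let $D$ be the diagonal matrix with $x^\top Dx=\sum_{u\in U}\alpha_ux_u^2+b\sum_{c\in C}x_c^2$, and put
\[Q_0:=\bigl((D+16B)^{-1}D\bigr)^\ell .\]
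Choose a $B$-orthonormal basis $\varphi_i$ with $D\varphi_i=\mu_iB\varphi_i$. Then $Q_0\varphi_i=q_i\varphi_i$, where $q_i=(\mu_i/(\mu_i+16))^\ell\in[0,1]$. Also $\mu_i(1-q_i)^2\le\mu_i\cdot16\ell/(\mu_i+16)\le16\ell$. Hence $\|Q_0x\|_B\le\|x\|_B$ and $\|x-Q_0x\|_D^2\le16\ell\|x\|_B^2$.

We claim that the number $r$ of indices with $\mu_i>16$ is at most $16|U|/b$. Ignore the vertices of $U$ with $d'_u=0$. Let $N$ be the $U\times C$ matrix with entries $(d'_ud_c)^{-1/2}$ on $E(U,C)$ and zeros elsewhere. For $x\in\R^V$, let $\hat x=(\hat x_U,\hat x_C)$ have coordinates $\sqrt{d'_u}\,x_u$ and $\sqrt{d_c}\,x_c$. If $x\ne0$ lies in the span of the $\varphi_i$ with $\mu_i>16$, then
\[4\|\hat x\|^2\ge x^\top Dx>16\,x^\top Bx\ge8\sum_{(u,c)\in E(U,C)}(x_u-x_c)^2=8\bigl(\|\hat x\|^2-2\hat x_U^\top N\hat x_C\bigr).\]
So $x\mapsto\hat x$ is injective on this span, and $2\hat x_U^\top N\hat x_C>\|\hat x\|^2/2$ there. By the min--max theorem, $N$ has at least $r$ singular values above $1/2$. The claim follows from
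\[\frac r4\le\|N\|_F^2=\sum_{(u,c)\in E(U,C)}\frac1{d'_ud_c}\le\frac{4|U|}b .\]
All other indices have $q_i\le2^{-\ell}\le1/n$. Since $b\le4|U|$, we get $\sum_iq_i^2=O(|U|/b)$.

The matrices $B$, $B^{-1}$ and $D$ have polynomially bounded norms, and each factor of $Q_0$ is a contraction in the $B$-norm. Fact~\ref{fact:chol} therefore gives a circuit $Q$ of size $\Ot(n)$ with $\|Q-Q_0\|\le n^{-c_0}$. It satisfies the stated bounds on $\|y\|_B$ and $h$, and $\sum_i\|Q\varphi_i\|_B^2=O(|U|/b)$.

Let $z$ be a sketch of $\sqrt3\,QZ_B$. Since $B^{-1}\preceq3Z_BZ_B^\top\preceq3B^{-1}$, for every $x$ with $\|x\|_B\le1$ we have
\[(y_u-y_v)^2\le\|Q^\top(e_u-e_v)\|_{B^{-1}}^2\le\|z_u-z_v\|^2 .\]
For the same reason,
\[\sum_{uv\in E}\|z_u-z_v\|^2\le12\tr(Q^\top LQB^{-1})\le12\sum_i\|Q\varphi_i\|_B^2=O(|U|/b).\]
Finally, apply Lemma~\ref{lem:rect} with an inverse polynomial $\theta$ that makes its additive error at most $n^{-2}$.
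\end{proof}

The lemma controls $\rho$ only on average. We obtain bounds for individual vertices by repeatedly setting aside the worse half.

\begin{lemma}\label{lem:blocks}
With $\Ot(1)$ neighborhood queries and $\Ot(n)$ time one can, with high probability, partition $E(V,V)$ into $O(\ell^3)$ \emph{blocks} $E(X,C)$. Each block comes with numbers $\alpha,b\ge1$, numbers $\tau_c>0$ for $c\in C$, and a circuit $Q$. Whenever $\|x\|_B\le1$, $y=Qx$ and $h=x-y$, the following hold.
\begin{itemize}
\item[(i)] Each $u\in X$ has at most $\alpha$ neighbors in $C$, and each $c\in C$ has at most $b$ neighbors in $X$.
\item[(ii)] $\|y\|_B\le2$ and $\alpha\|h_X\|^2+b\|h_C\|^2=O(\ell)$.
\item[(iii)] For $c\in C$, $\sum_{u\in N(c)\cap X}(y_u-y_c)^2\le\tau_c$.
\item[(iv)] For $u\in X$, $\sum_{c\in N(u)\cap C}(y_u-y_c)^2=O(\ell/b)$ and $\sum_{c\in N(u)\cap C}\tau_c=O(\ell)$.
\end{itemize}
\end{lemma}
\begin{proof}
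We work in phases. At the start of a phase the unassigned pairs are $E(U,V)$, where initially $U=V$. Group the vertices that have a neighbor in $U$ into $O(\ell)$ classes $C_b$, by the rounded estimate $b$ of their number of neighbors in $U$. For each class, compute rounded estimates $\alpha_u$ of $|N(u)\cap C_b|$, and let $Q_b$ and $\rho_b$ be given by Lemma~\ref{lem:filter}. For $c\in C_b$, let $\tau_c$ overestimate $\sum_{u\in N(c)\cap U}\rho_b(u,c)$ by at most a constant factor. Then $\tau_c\ge n^{-2}$ and $\sum_{c\in C_b}\tau_c=O(|U|/b)$. For $u\in U$ define
\[\operatorname{cost}(u):=\sum_b\ \sum_{c\in N(u)\cap C_b}\bigl(b\,\rho_b(u,c)+\tau_c\bigr).\]
Each $c\in C_b$ has at most $b$ neighbors in $U$, so each class contributes $O(|U|)$ to the total cost. The total is therefore $O(\ell|U|)$.

Estimate all costs within a constant factor, and remove from $U$ the $\lceil|U|/2\rceil$ vertices with the smallest estimates. Each has cost $O(\ell)$. For each class $C_b$ and each power of two $\alpha$, output a block with $C=C_b$ and $Q=Q_b$, where $X$ is the set of removed vertices whose estimate for this class is $\alpha_u=\alpha$. Properties (i)--(iii) follow from the construction and Lemma~\ref{lem:filter}, and (iv) follows from the cost bound. There are $O(\ell)$ phases with $O(\ell^2)$ blocks each.
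\end{proof}

\subsection{Approximating a Block}

We first give an additive approximation. Sampled rows and columns of a matrix $N$ approximate $NN^\top$ and $NN^\top N$, and these two matrices determine $N$.

\begin{lemma}\label{lem:additive}
Let $A$ be the $X\times C$ adjacency matrix of a block, and let $\delta\in(0,1)$. With $\poly(\ell/\delta)$ neighborhood queries and $n\poly(\ell/\delta)$ time one can compute, with high probability, a circuit $\widehat A$ with $\|\widehat A-A\|\le\delta\sqrt{\alpha b}$.
\end{lemma}
\begin{proof}
Put $N:=A/\sqrt{\alpha b}$. By (i), $\|N\|\le1$, the columns of $N$ have norm at most $\alpha^{-1/2}$, and its rows have norm at most $b^{-1/2}$. Let $\Lambda\ge c_0\ell$. Sample the columns with probability $p=\min\{1,\Lambda/\alpha\}$ and the rows with probability $q=\min\{1,\Lambda/b\}$, all independently. Let $S$ and $T$ be the diagonal matrices with entries $1/p$ on the sampled columns and $1/q$ on the sampled rows, respectively. With high probability each row of $A$ has at most $2p\alpha\le2\Lambda$ ones in sampled columns, and each column has at most $2\Lambda$ ones in sampled rows. Lemma~\ref{lem:list}(b) therefore reveals the sparse matrices $NS$ and $TN$.

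Let $P:=NSN^\top=p(NS)(NS)^\top$. If $p=1$ then $P=NN^\top$. Otherwise Fact~\ref{fact:bern} applies with $\nu=1/\Lambda$. In both cases $\|P-NN^\top\|\le\theta$, where $\theta=O(\sqrt{\ell/\Lambda})\le1$. In particular $0\preceq P\preceq2I$.

Each column $Pe_u$ is a sum of at most $2p\alpha$ columns of $N$, scaled by $1/(p\sqrt{\alpha b})$. Hence $\|Pe_u\|\le2/\sqrt b$. Fix $S$, and write
\[PTN-PN=\sum_u(T_{uu}-1)\,Pe_ue_u^\top N .\]
This is zero if $q=1$. Otherwise each term has norm at most $2/\Lambda$, and the two variance matrices are bounded by $P^2/\Lambda$ and $4N^\top N/\Lambda$. Fact~\ref{fact:bern} gives $\|PTN-PN\|\le\theta$, so $\|PTN-NN^\top N\|\le2\theta$.

Set $j:=\lceil4/\delta^2\rceil$ and $\widehat N:=\sum_{i=0}^{j-1}(I-P)^iPTN$. Both $I-P$ and $I-NN^\top$ have norm at most $1$, so their $i$th powers differ by at most $i\theta$. Thus $\widehat N$ is within $3j^2\theta$ of
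\[\sum_{i=0}^{j-1}(I-NN^\top)^iNN^\top N=N-(I-NN^\top)^jN .\]
The last term has norm at most $\max_{s\in[0,1]}s(1-s^2)^j\le j^{-1/2}\le\delta/2$. Choose $\Lambda=O(\ell/\delta^{10})$ so that $3j^2\theta\le\delta/2$, and return $\widehat A:=\sqrt{\alpha b}\,\widehat N$.
\end{proof}

\begin{lemma}\label{lem:operator}
Given a preconditioner $B$ satisfying \eqref{eq:inv}, one can compute with high probability a circuit for a matrix $\widetilde M\approx_\eps M$, using $\poly(\ell/\eps)$ neighborhood queries and $n\poly(\ell/\eps)$ time.
\end{lemma}
\begin{proof}
The form $2x^\top Lx$ is the sum of $(x_u-x_c)^2$ over all blocks and all their pairs $(u,c)$. Fix a block $E(X,C)$ and an accuracy $\delta$. For $\|x\|_B\le1$, $y=Qx$ and $h=x-y$, we use the identity
\begin{equation}\label{eq:split}
(x_u-x_c)^2=(x_u-y_c)^2-(y_u-y_c)^2+(y_u-x_c)^2-2h_uh_c .
\end{equation}
We approximate the sum of each of the four terms over the block. By (i), (ii) and $L\preceq B$, each of the first three sums is $O(\ell)$. Put $\Lambda:=c_0^2\ell^3/\delta^2$.

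Group the first two terms by $c$. By (ii) and (iii), the group of $c$ in either term is at most $2\|h_X\|^2+2\tau_c=O(\ell/\alpha+\tau_c)$. Sample each $c\in C$ with probability $\min\{1,\Lambda(1/\alpha+\tau_c)\}$. By Fact~\ref{fact:bern}, both sums are preserved up to $\delta$. By (i) and (iv), every $u\in X$ has $O(\Lambda\ell)$ sampled neighbors with high probability. Lemma~\ref{lem:list}(b) thus reveals all the sampled groups.

Group the third term by $u$. By (ii) and (iv), each group is at most $2\|h_C\|^2+O(\ell/b)=O(\ell/b)$. Sample each $u\in X$ with probability $\min\{1,\Lambda/b\}$. The sum is again preserved up to $\delta$. Every $c\in C$ has $O(\Lambda)$ sampled neighbors, so these groups can also be listed.

The fourth term sums to $-2h_X^\top Ah_C$. Replace $A$ by the circuit of Lemma~\ref{lem:additive}. By (ii), the error is at most
\[2\delta\sqrt{\alpha b}\,\|h_X\|\,\|h_C\|\le\delta\bigl(\alpha\|h_X\|^2+b\|h_C\|^2\bigr)=O(\delta\ell).\]

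All these bounds hold for all $x$ simultaneously. Each approximation is a quadratic form in $x$ whose symmetric matrix has a circuit of size $n\poly(\ell/\delta)$. Let $\widetilde M$ be $\gamma I$ plus half the sum of these matrices over the $O(\ell^3)$ blocks, with the signs in \eqref{eq:split}. For every $x$,
\[|x^\top(\widetilde M-M)x|\le O(\delta\ell^4)\,\|x\|_B^2\le O(\delta\ell^4\kappa)\,x^\top Mx .\]
Take $\delta=\eps/(c_0\ell^4\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\eps<1/n$, learn $G$ with $n$ queries, and compute the circuits in (a) exactly. So we may assume $1/n\le\eps\le1/10$. Run the iteration from the proof of Theorem~\ref{thm:real} with two changes. Degree queries are answered by Lemma~\ref{lem:list}. The matrix $\widetilde M\approx_{1/10}M$ needed by Lemma~\ref{lem:normal} is obtained from the current $B$ by Lemma~\ref{lem:operator}. This proves (b).

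The graph in (b) has the same components as $G$. We can therefore apply the orthogonal projection $\Pi$ onto the range of $L$ in $O(n)$ time. At the final value $\gamma\le n^{-9}$, apply Lemmas~\ref{lem:operator} and~\ref{lem:normal} with accuracy $\eps$. They give $\widetilde M\approx_\eps M$ and $Z$ with $ZZ^\top\approx_{3\eps}M^{-1}$. Since $\gamma\le\eps n^{-2}$, we have $\Pi M\Pi\approx_\eps L$ and $\Pi M^{-1}\Pi\approx_\eps L^+$. Return $\Pi\widetilde M\Pi$ and $\Pi Z$, and rescale $\eps$ by a constant.
\end{proof}

Corollary~\ref{cor:apps} is derived in Appendix~\ref{app:apps}.

\section{Algorithms on Clique Covers}\label{sec:cover}

We treat cliques and bicliques together. A cover is a list of pairs $(X_i,Y_i)$ such that distinct vertices $u,v$ are adjacent exactly when $(u,v)\in X_i\times Y_i$ for some $i$. A clique has $X_i=Y_i$, and a biclique is listed in both orders. Let $f(v)$ be the number of indices $i$ with $v\in X_i$, so that $\sum_vf(v)=\sigma$.

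Call a symmetric function $\lambda(u,v)\ge0$ with $\lambda(v,v)=0$ \emph{samplable} if, for each $i$, preprocessing time $\Ot(|X_i|+|Y_i|)$ suffices to compute its total over $X_i\times Y_i$ and then to draw pairs from $X_i\times Y_i$ in proportion to $\lambda$, in expected time $\Ot(1)$ each.

\begin{lemma}\label{lem:poisson}
Let $\lambda$ be samplable. One can generate a multiset that contains each edge $uv$ of $G$ an independent $\operatorname{Poisson}(\lambda(u,v))$ number of times, in expected time
\[\Ot\Bigl(\sigma+\sum_{uv\in E}\lambda(u,v)\min\{f(u),f(v)\}\Bigr).\]
\end{lemma}
\begin{proof}
Order the vertices by increasing $f$, and permute the cover at random. Store each $Y_i$ in a search tree. For each $u$, list the indices $i$ with $u\in X_i$ in the permuted order. From each $X_i\times Y_i$, draw a Poisson number of pairs whose mean is the total of $\lambda$ there. Discard a drawn pair $(u,v)$ unless $u$ precedes $v$. Otherwise scan the list of $u$ up to the first index $j$ with $v\in Y_j$, and keep the pair if $j=i$.

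For each edge, the draws of exactly one index are kept, so the output has the stated distribution. Suppose that $u$ precedes $v$ and that $(u,v)$ lies in $r\le f(u)$ of the products. The edge is drawn $2r\lambda(u,v)$ times in expectation, independently of the permutation. A scan for it has expected length $(f(u)+1)/(r+1)$. Its expected cost is therefore $\Ot(\lambda(u,v)f(u))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}(a) and (c)]
Let $R_{uv}$ be the effective resistance of an edge. Apply Theorem~\ref{thm:main} with accuracy $1/2$, and let $z$ be a sketch of $2Z$. Then $R_{uv}\le\|z_u-z_v\|^2=O(R_{uv})$. Put $\Lambda:=c_0\ell/\eps^2$ and $\lambda(u,v):=\Lambda\|z_u-z_v\|^2$.

This function is samplable. Let $g_v$ be the squared distance from $z_v$ to the mean of $z$ over $X_i$. The quantities $\|z_u-z_v\|^2$ and $g_u+g_v$ have the same sum over $X_i\times Y_i$, and the first is at most twice the second. We can therefore draw in proportion to $g_u+g_v$ and use rejection sampling, which accepts with probability $1/2$.

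Let $V_t:=\{v:f(v)\ge t\}$. The resistances of the edges inside $V_t$ sum to $\tr(L^+L_{G[V_t]})\le|V_t|$, because $L_{G[V_t]}\preceq L$ has rank at most $|V_t|$. Hence
\[\sum_{uv\in E}R_{uv}\min\{f(u),f(v)\}\le\sum_{t\ge1}|V_t|=\sigma ,\]
and Lemma~\ref{lem:poisson} takes $\Ot(\Lambda\sigma)$ expected time. The expected number of samples lies between $\Lambda$ and $O(\Lambda n)$, and with high probability the actual number is within a factor $1\pm\eps$ of it. Conditioned on this number, the samples are independent and proportional to $\lambda$. Give each sample weight $1/\lambda(u,v)$. By the theorem of Spielman and Srivastava~\cite{SS} on sampling by resistances, $L_H\approx_{O(\eps)}L$ with high probability. Restarting any run that exceeds twice the expected time bound gives (a).

For (c), the Orthogonal Vectors hypothesis~\cite{Wil} states that for each $\delta>0$ there is $c$ such that no randomized $O(N^{2-\delta})$-time algorithm decides whether two sets of $N$ vectors in $\{0,1\}^{c\log N}$ contain an orthogonal pair, one vector from each set. Take the $n=2N$ vectors as vertices. Use one clique for each of the two sets, and for each coordinate one clique on the vectors with a $1$ there. Then $\sigma=O(N\log N)$, and $G$ is complete exactly when no orthogonal pair exists. Completeness is equivalent to each of the following: the minimum cut is $n-1$; the largest core number is $n-1$; the maximum density is $(n-1)/2$.
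\end{proof}

For the minimum cut in part (b), run the nearly linear time algorithm of Karger~\cite{Kar} on the sparsifier. Core numbers and densest subgraph follow from Lemma~\ref{lem:poisson} and known sampling arguments; see Appendix~\ref{app:cores}.

\section{Conclusion}\label{sec:conc}

Any representation on which one step of breadth-first search is fast also supports fast approximate spectral computation. Overlap among the pieces of a representation obstructs exact answers, but costs only polylogarithmic factors for approximate ones.

Three questions remain. Can the circuit of Theorem~\ref{thm:main} be replaced by a graph of the same accuracy in nearly linear time, at least for DAG compressions? Can Theorem~\ref{thm:cover}(b) be achieved in $O(\sigma)$ space? What is the least number of neighborhood queries needed, as a function of $n$ and $\eps$?

\section*{AI Usage Disclosure}
This paper, including its proofs, was produced by an AI system. It has not been refereed or formally verified.

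\appendix
\section{Deferred Details}\label{app:deferred}

\subsection{Proof of Lemma~\ref{lem:list}}\label{app:list}

Label the vertices by $\ell$-bit strings. For a set $S$, let $S_{i,a}$ be the set of its members whose $i$th bit is $a$. A vertex differs from each of its neighbors in some bit. The union of the answers to the $2\ell$ queries $S_{i,a}$ is therefore the set of all vertices with a neighbor in $S$, including those inside $S$.

Apply this stronger query to each $S_{i,a}$. A vertex $v$ has exactly one neighbor in $S$ if and only if, for every $i$, it has a neighbor in exactly one of $S_{i,0}$ and $S_{i,1}$. In that case the answers spell out the neighbor.

Let $S$ contain each member of $Y$ independently with probability $2^{-i}$. Suppose that $v$ has $d\ge1$ neighbors in $Y$. At the rate with $1/4<d2^{-i}\le1/2$, exactly one of them lies in $S$ with probability at least $1/8$. At any rate, a neighbor isolated in this way is uniformly distributed. Repeating $O(j\ell)$ times for each $i\le\ell+1$ proves (a). Part (b) follows from (a) with $O(j\ell)$ samples, by the coupon collector bound.

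For (c), apply (b) with threshold $c_0j\ell$ to one random subset of $Y$ at each rate $2^{-i}$, starting from rate $1$. For each $v$, take the largest rate at which the threshold is not exceeded, and divide the count by the rate. By Chernoff bounds, either this rate is $1$ or the expected count at this rate is at least $c_0j\ell/4$, and all counts with such an expectation have relative error at most $j^{-1/2}$.\qed

\subsection{Proof of Corollary~\ref{cor:apps}}\label{app:apps}

The vector $ZZ^\top b$ solves the linear system to relative error $\eps$. The power method on $ZZ^\top$ approximates $\|L^+\|$, which is the reciprocal of the least nonzero eigenvalue. Within a component, effective resistances are approximated by squared distances between rows of $Z$, and a Gaussian projection to dimension $O(\ell/\eps^2)$ preserves these within $1\pm\eps$.

For the minimum $s$--$t$ cut, we may assume that $G$ is connected. We use the following result of~\cite{RST,Peng}. For a connected graph $H$ with polynomially bounded weight ratio, one can compute in nearly linear time $O(\log n)$ partitions of $V$ with this property: if $g\in\R^V$ sums to zero and $|g(P)|\le\cut_H(P)$ for all their parts $P$, then $|g(S)|\le\Ot(1)\cut_H(S)$ for all $S\subseteq V$. Apply it to the graph of Theorem~\ref{thm:main}(b), whose weights lie in a polynomial range by construction. The same property then holds for the cuts of $G$, with some factor $a=\Ot(1)$. Discard the part $V$ if it occurs, and put $\eta:=\eps/(c_0a)$.

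For each partition, the subgraph of edges joining different parts supports neighborhood queries with overhead $O(\ell)$. Indeed, for each bit of the part label and each value of that bit, query the members of $S$ with that value and keep the answers with the opposite value. Lemma~\ref{lem:list} on this subgraph gives estimates $c_P\in[\cut(P),2\cut(P)]$.

For $\phi\in\R^V$, define $g_\phi(u):=\sum_{v\in N(u)}\operatorname{sign}(\phi_u-\phi_v)$. Edges inside $S$ cancel in $g_\phi(S)$, so $|g_\phi(S)|\le\cut(S)$. For the same reason, parts (a) and (c) of Lemma~\ref{lem:list} on the subgraph above, with Hoeffding's inequality, estimate every $g_\phi(P)$ within $\eta\cut(P)$.

Let $\mathrm{OPT}$ be the minimum cut value. By trying all powers of $1+\eps$, we may assume a value $F\in[(1+\eps)\mathrm{OPT},(1+\eps)^2\mathrm{OPT}]$. Put $d:=F(e_s-e_t)$. Run multiplicative weights for $O(\ell/\eta^2)$ rounds, with one expert for each part $P$ and each sign $\xi\in\{\pm1\}$. Given the current distribution $\pi$, set
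\[\phi:=\sum_{P,\xi}\pi_{P,\xi}\,\xi\,\mathbf 1_P/c_P ,\]
and give expert $(P,\xi)$ the gain $\xi(d(P)-g_\phi(P))/c_P$. The gains are $O(1)$ in absolute value and are known within $\eta$. Their mean under $\pi$ is $F(\phi_s-\phi_t)-\sum_{uv\in E}|\phi_u-\phi_v|$.

Suppose that this mean is never positive. By the regret bound, the average $\bar g$ of the vectors $g_\phi$ satisfies $|d(P)-\bar g(P)|\le O(\eta)\cut(P)$ for all parts. On the side of a minimum cut containing $s$, we get $F-\mathrm{OPT}\le O(\eta a)\mathrm{OPT}<\eps\,\mathrm{OPT}$, a contradiction.

So the mean is positive in some round. Cutting that $\phi$ at a uniformly random threshold between $\phi_t$ and $\phi_s$ gives an $s$--$t$ cut of expected size less than $F$. Every such cut has size at least $\mathrm{OPT}$, so its size is $(1+O(\eps))\mathrm{OPT}$ with probability at least $1/2$. Try $O(\ell)$ thresholds in every round with $\phi_s>\phi_t$, estimate the cuts by Lemma~\ref{lem:list}(c), and return the smallest.\qed

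\subsection{Core Numbers and Densest Subgraph}\label{app:cores}

Assume $\eps\le1/4$ and put $\Lambda:=c_0\ell/\eps^2$. For real $k>0$, let $\core(k)$ be the largest vertex set that induces minimum degree at least $k$. The vertices outside it can be ordered so that each has fewer than $k$ neighbors among the later ones and $\core(k)$. We call this a peeling order.

For $k=n,\ n/(1+\eps),\ n/(1+\eps)^2,\dots$ down to $1/2$, we compute a set $S_k$ with
\[\core((1+\eps)k)\subseteq S_k\subseteq\core((1-\eps)k).\]
Let $S$ be the previous set, initially empty. Then $\core(2k)\subseteq S\subseteq\core((1-\eps)k)$. Apply Lemma~\ref{lem:poisson} with $\lambda=\Lambda/k$ on pairs of distinct vertices that are not both in $S$, and $\lambda=0$ elsewhere. This function is samplable by direct counting. Repeatedly delete a vertex outside $S$ that has fewer than $\Lambda$ sampled edges to undeleted vertices, and let $S_k$ be what remains.

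With high probability, each vertex of $\core((1+\eps)k)\setminus S$ has at least $\Lambda$ sampled edges inside that core, so no vertex of that core is deleted. Likewise, in a fixed peeling order for $\core((1-\eps)k)$, each vertex has fewer than $\Lambda$ sampled edges to later vertices and the core. By induction along the order, all these vertices are deleted. This proves both inclusions.

A peeling order for $\core(2k)$ orients the edges with $\lambda>0$ with outdegree less than $2k$. Charging each edge to its tail bounds the sum in Lemma~\ref{lem:poisson} by $2\Lambda\sigma$. The total time is $\Ot(\sigma/\eps^3)$. The largest $k$ with $v\in S_k$ is within $1\pm O(\eps)$ of the core number of $v$.

The maximum density $\rho^*:=\max_S|E(G[S])|/|S|$ is within a constant factor of the largest estimated core number $\hat k$. Apply Lemma~\ref{lem:poisson} with $\lambda=\Lambda/\hat k$ on all pairs of distinct vertices. The same charging gives time $\Ot(\Lambda\sigma)$ and $O(\Lambda n)$ samples. The number of samples inside a set $S$ is Poisson with mean at most $\lambda\rho^*|S|$. It deviates from its mean by more than $\eps\lambda\rho^*|S|$ with probability $n^{-\Omega(c_0|S|)}$. By a union bound, all densities are preserved up to $\eps\rho^*$ after scaling. Running the nearly linear time $(1+\eps)$-approximation of~\cite{CQT} on the sample completes the proof of Theorem~\ref{thm:cover}(b).\qed

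\section{Additional Related Work}\label{app:related}

\subsection{Related Work on Laplacian Recovery}

The outer structure of Section~\ref{sec:precond} follows~\cite{JLM,JLT}. Those papers also combine matrix multiplicative weights~\cite{AK} with a decreasing regularizer, a device used earlier for streaming sparsification~\cite{KLMMS}. The closest work is~\cite{JLT}, which represents dense weightings by vertex partitions obtained from rounded sketches. Our gain over it comes from Lemma~\ref{lem:transport}. That lemma weights each part by measured degrees, and it loses only a constant factor of the weight over all refinement rounds. Its role resembles that of the matching player in the cut-matching game~\cite{KRV}. The Schatten-norm potential and the inequality $\tr X'^p\le\tr(X^{p-1}X')$ appear in robust statistics~\cite{JLT20}.

Estimating the sizes of reachability sets without forming them is due to Cohen~\cite{Coh}. Sampled stars were used for edge connectivity in~\cite{AEG}, and Lemma~\ref{lem:additive} is in the spirit of CUR decompositions~\cite{DKM}. Cheng et al.~\cite{CCL} sparsify powers of a random walk. There a pair is weighted by the probability of walking between its ends, whereas here each represented pair has weight one.

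\subsection{Related Work on Sampling from Covers}

Lemma~\ref{lem:poisson} combines the union-sampling method of Karp, Luby and Madras~\cite{KLM} with the rule of charging an edge to its cheaper endpoint~\cite{CN,UP}. The sampling arguments in Appendix~\ref{app:cores} are adapted from~\cite{ELM} for cores and from~\cite{MTVV} for densest subgraph. Sketch-based algorithms for these two problems on related implicit graphs were given by Tatti~\cite{Tat} and by Niu et al.~\cite{NLJL}. We include the two problems, and the elementary reduction in Theorem~\ref{thm:cover}(c), because they are named in the question of~\cite{UP}. The main contributions are Theorems~\ref{thm:main}, \ref{thm:real} and~\ref{thm:cover}(a).

\end{document}
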